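\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\title[Generic tori and first order rigidity]{Generic tori in lattices and first order rigidity in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{22E40, 20G30, 03C60}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bb}[1]{{\mathbb{#1}}}
\newcommand{\fk}[1]{{\mathfrak{#1}}}
\newcommand{\cl}[1]{{\mathcal{#1}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\begin{abstract}
Let $\Gamma$ be an irreducible arithmetic lattice of higher rank, in any characteristic. Then $\Gamma$ has no proper finitely generated elementary extension. We deduce that $\Gamma$ is determined among finitely generated groups by its first order theory, except possibly when $\Gamma$ is uniform and is defined over a rational function field with at most two places at infinity. This proves two predictions of Avni, Lubotzky and Meiri, one for non-uniform lattices in positive characteristic and one for uniform lattices in characteristic zero.
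\end{abstract}

\maketitle

\section{Introduction}

A finitely generated group $\Gamma$ is {\it first order rigid} if every finitely generated group which satisfies the same first order sentences as $\Gamma$ is isomorphic to $\Gamma$. We study this property for the following groups.

Let $k$ be a global field, $S$ a finite nonempty set of places containing the archimedean ones, and $O$ the ring of $S$-integers. Let $H$ be an absolutely simple adjoint $k$-group such that
$$d=\sum_{v\in S}\operatorname{rank}_{k_v}H\ \ge\ 2 .$$
We may and do assume that $H$ is isotropic at each non-archimedean place in $S$. A {\it higher rank lattice} is a linear group $\Gamma$ with finite centre $Z(\Gamma)$ such that $\Gamma/Z(\Gamma)$ is isomorphic to a subgroup of $H(k)$ commensurable with $H(O)$. It is {\it uniform} if $H$ is anisotropic over $k$. By the arithmeticity theorem \cite{Mar,Ve}, the definition covers the finitely generated irreducible lattices in semisimple groups of rank at least two over local fields.

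\begin{theorem}\label{main}
A higher rank lattice $\Gamma$ is first order rigid in each of the following cases.
\begin{itemize}
\item[(a)] $k$ has positive characteristic and $\Gamma$ is not uniform.
\item[(b)] $k$ has positive characteristic, $\Gamma$ is uniform, and $k$ has positive genus or $\sum_{v\in S}\deg v\ge3$.
\item[(c)] $k$ has characteristic zero.
\end{itemize}
\end{theorem}

Recall that a subgroup $\Gamma$ of $\Delta$ is {\it elementary} if every first order sentence with parameters in $\Gamma$ has the same truth value in the two groups. Theorem \ref{main} will be deduced from the next result, which has no exceptions.

\begin{theorem}\label{extension}
If a higher rank lattice $\Gamma$ is an elementary subgroup of a finitely generated group $\Delta$, then $\Delta=\Gamma$.
\end{theorem}

Z. Sela \cite[Theorem 7.6]{Sel} showed that a torsion-free uniform lattice $\Gamma$ of real rank one has the same theory as $\Gamma*\bb Z$. On the other hand N. Avni, A. Lubotzky and C. Meiri \cite{ALM} proved that non-uniform higher rank lattices in characteristic zero are first order rigid. They reported that they could treat many non-uniform lattices in positive characteristic, and they predicted affirmative answers to two questions \cite[Section 1]{ALM}.
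\begin{itemize}
\item[$\bullet$] Is every non-uniform higher rank lattice in positive characteristic first order rigid?
\item[$\bullet$] Are uniform higher rank lattices first order rigid?
\end{itemize}
Avni and Meiri \cite{AM1,AM2} later obtained the stronger property of bi-interpretability with $\bb Z$ for non-uniform lattices in characteristic zero and for certain uniform lattices in spin groups. Chevalley groups over rings have been treated by interpreting the ring in the group \cite{ST,BG}. Theorem \ref{main} answers the first question. It answers the second in characteristic zero, which is the setting of \cite{ALM}, and in positive characteristic apart from the lattices in Remark \ref{left}.

The starting point is the article of G. Robertson and T. Steger \cite{RS}. They use the irreducible tori of G. Prasad and A. Rapinchuk \cite{PR} to produce a malnormal subgroup $\bb Z^d$ in a torsion-free uniform real lattice. That subgroup is the centralizer of a generic element. In Section \ref{tori} we show that a single first order sentence records the abundance of such centralizers. In Section \ref{rings} we show that, once a transcendental entry is allowed, irreducibility of the torus forces a generic centralizer to have rank at most one. Theorem \ref{extension} follows by comparing these facts. Its proof uses neither unipotent elements nor the congruence subgroup property.

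Several other ideas are borrowed. Recovering $d$ from centralizers goes back to Prasad and Raghunathan \cite{PRg}. The passage from an elementary embedding to an isomorphism is the strategy of \cite{ALM}, where quotients of centralizers by powers also appear. The finite set in Proposition \ref{many} is constructed as in \cite{AMS}, and Section \ref{rings} adapts N\'eron's specialization argument \cite[Section 11.1]{Se2}.

\section{Generic tori in lattices}\label{tori}

Until Section \ref{rigidity} we assume that $\Gamma\subset H(k)$. Then $\Gamma$ is Zariski dense and finitely generated \cite{Mar,Be}, and the orders of its torsion elements are bounded. Embed $H$ in $\GL_n$ by the adjoint representation and let $\pi:G\to H$ be the simply connected cover. Fix a model of $G$ over $O$, and disregard the finitely many primes at which it has bad reduction. Write $k_S=\prod_{v\in S}k_v$.

Call a subset $\Omega$ of $G(k)$ {\it large} if, outside any given finite set of primes of $O$, there are distinct primes $\fk p_1,\dots,\fk p_r$ and points $y_i\in G(O/\fk p_i)$ such that $\Omega$ contains every $\gamma\in G(k)$ which, for each $i$, is integral at $\fk p_i$ and reduces to $y_i$. Large sets have the following properties.
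\begin{itemize}
\item[(1)] A finite intersection of large sets is large.
\item[(2)] A large set is dense in $G(k_S)$, by weak approximation.
\item[(3)] If $\Omega$ is large then $\pi(\Omega)$ contains a coset in $\Gamma$ of a normal subgroup of finite index.
\end{itemize}
Property (3) follows from strong approximation \cite[Section II.6]{Mar}, since $\pi(G(O))$ is commensurable with $\Gamma$ \cite[Section I.3.2]{Mar}.

\begin{lemma}\label{cheb}
Let $\cl A\supset O$ be a normal domain, finitely generated over $O$. Let $\Phi$ be the group of a connected finite \'etale Galois cover of $\Spec\cl A$, and let $\tau\in\Phi$. For infinitely many $\fk p$ there is an $O$-homomorphism $\cl A\to O/\fk p$ whose Frobenius class contains $\tau$.
\end{lemma}

\begin{proof}
The closed points whose Frobenius class contains $\tau$ have positive Dirichlet density \cite[Theorem 7]{Se1}. The points over a fixed $\fk p$ have density zero. So do the points whose residue field is bigger than that of the prime below them, because their contribution to the Dirichlet series at $s=\dim\cl A$ is bounded by a multiple of $\sum_{\fk p}|O/\fk p|^{-2}$.
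\end{proof}

The next lemma is a form of Hilbert's irreducibility theorem. The method is that of \cite{PR}; see also \cite{Co}.

\begin{lemma}\label{hilbert}
Let $F$ be a finitely generated extension field of $k$, and let $V_0$ be a dense open subset of $G_F$. Given a connected finite \'etale Galois cover of $V_0$, the set of $\gamma\in G(k)\cap V_0(F)$ over which the fibre is connected is large.
\end{lemma}

\begin{proof}
Let $\Phi$ be the Galois group. After shrinking $V_0$, the cover extends to an \'etale cover of the spectrum of a normal ring $\cl A=\cl O[G][1/f]$, where $\cl O$ is a normal finitely generated $O$-algebra with fraction field $F$. For $\tau\in\Phi$, Lemma \ref{cheb} provides a map $\cl A\to O/\fk p$. This determines a maximal ideal $\fk m$ of $\cl O$ and a point $y\in G(O/\fk p)$. If $\gamma$ reduces to $y$ then $\gamma$ lifts the map to $\cl A\to\cl O_{\fk m}$. The Galois group of the fibre over $\gamma$ therefore contains a conjugate of $\tau$. Use a different prime for each $\tau$. A subgroup of $\Phi$ which meets every conjugacy class is equal to $\Phi$.
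\end{proof}

Let $G^\circ\subset G$ be the set of elements whose image in $H$ has a maximal torus as its centralizer. It is open and dense \cite[Section 2]{St}. Over a field $F$ which splits $G$, let $X$ be the variety of pairs $(g,B)$, where $B$ is a Borel subgroup containing $g$. Then $X$ is smooth and geometrically irreducible, and $X\to G$ is proper. Over $G^\circ$ this map is a torsor under the Weyl group $W$.

\begin{proposition}\label{many}
There is a finite subset $\Xi$ of $\Gamma$ such that for every $g\in\Gamma$ there exists $h\in\Xi$ for which $Z_\Gamma(gh)$ is a finitely generated abelian group of rank $d$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{hilbert} to $X$, with $F$ finite over $k$. We obtain a large set $\Omega$ such that the centralizer of each element of $\pi(\Omega)$ is a maximal torus $T$ on whose character group the Galois action includes $W$. Thus $T$ is irreducible and anisotropic over $k$. By Dirichlet's unit theorem, $T\cap\Gamma$ is a uniform lattice in $T(k_S)$, finitely generated of rank $\sum_{v\in S}\operatorname{rank}_{k_v}T$. Choose a coset $g_0\Gamma'\subset\pi(\Omega)$ as in (3).

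For $v\in S$, let $n_v$ be the dimension of the unipotent radical of a minimal parabolic $k_v$-subgroup, and put $\rho_v=\bigwedge^{n_v}\Ad$. Call $g\in H(k_v)$ {\it $v$-regular} if $\rho_v(g)$ has a unique eigenvalue of largest absolute value, counting multiplicity. If $g$ lies in a maximal $k_v$-torus $T$, the roots with $|\alpha(g)|_v>1$ are those of the unipotent radical of a parabolic $k_v$-subgroup. Hence $g$ is $v$-regular exactly when there are $n_v$ such roots. In that case the parabolic subgroup is minimal, and $T$ contains a maximal $k_v$-split torus. It is therefore enough to find $\Xi$ such that some $hg$ lies in $g_0\Gamma'$ and is $v$-regular for all $v\in S$, since $hg$ is conjugate to $gh$.

By (2), some element of $\pi(\Omega)$ is $v$-regular for all $v\in S$. Let $T$ be its centralizer. Since $T\cap\Gamma'$ is cocompact in $T(k_S)$, it contains an element $a$ which is $v$-regular for all $v\in S$. The normalized powers of $\rho_v(a)$ converge to a projection $e_v\otimes e_v^*$ of rank one.

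Let $\cl K_v$ be the closure of $\rho_v(H(k_v))$ in the projective space of matrices, and let $m_v\in\cl K_v$. By the Cartan decomposition, $m_v=\rho_v(\kappa)m'_v\rho_v(\kappa')$, where $m'_v$ is a limit of elements of the closed Weyl chamber determined by $a$. Since $e_v$ is a highest weight vector, $e_v^*(m'_ve_v)\ne0$. Thus
$$(b,b')\mapsto e_v^*\bigl(\rho_v(b)\,m_v\,\rho_v(b')\,e_v\bigr)$$
is a nonzero regular function on $H\times H$. By Zariski density, one pair $(b,b')\in\Gamma'\times\Gamma'$ makes it nonzero for all $v\in S$ at once. By compactness, finitely many pairs serve for all $(m_v)\in\prod\cl K_v$, with a uniform lower bound when each $m_v$ has norm one.

Hence there is an exponent $j$ such that, for every $g\in\Gamma$, one of these pairs makes $a^jbgb'$ $v$-regular for all $v\in S$. The same is then true of its conjugate $b'a^jbg$. Let $\Xi$ consist of the elements $b'a^jbc$, where $c$ runs through a set of coset representatives for $\Gamma/\Gamma'$. Given $g$, choose $c$ with $cg\in g_0\Gamma'$ and apply the preceding argument to $cg$.
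\end{proof}

\section{Centralizers over larger rings}\label{rings}

In this section we prove the counterpart of Proposition \ref{many}.

\begin{proposition}\label{few}
Let $R\supset O$ be a domain, finitely generated over $O$, with fraction field $K$. Suppose that $x\in H(K)$ has an entry which is transcendental over $k$. Then, for all $\gamma$ in a large subset of $G(k)$, the centralizer of $\pi(\gamma)x$ in $H(K)\cap\GL_n(R)$ is a finitely generated abelian group of rank at most one.
\end{proposition}

We are free to enlarge $R$ and $K$. Choose a field $F$ between $k$ and $K$ such that $K/F$ has transcendence degree one and $x$ is not algebraic over $F$. After finite extensions of $K$ and $F$, we may assume the following.
\begin{itemize}
\item[$\bullet$] $G$ splits over $F$, and $R$ is normal.
\item[$\bullet$] $K=F(C)$ and $R\subset F[C]$, where $C$ is a smooth geometrically irreducible affine curve over $F$.
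\item[$\bullet$] $x=\pi(\tilde x)$, where $\tilde x:C\to G$ is a nonconstant morphism.
\end{itemize}

Put $V=G_F$ and $L=F(V)$, and define $\mu:V\times C\to G$ by $\mu(y,t)=y\,\tilde x(t)$. The map $(y,t)\mapsto(\mu(y,t),t)$ is an automorphism of $G\times C$, so the pullback of $X$ along $\mu$ is isomorphic to $X\times C$. Let $Y$ be the normalization of $V\times C$ in the function field of this pullback. Over $\mu^{-1}(G^\circ)$ it is the $W$-torsor of Borel subgroups containing $\mu(y,t)$. We regard $Y$ as a family of curves over $V$, with generic fibre $Y_L$.

\begin{lemma}\label{geometry}
For each prime divisor $D$ of $V$, the set $D\times C$ meets $\mu^{-1}(G^\circ)$. The curve $Y_L$ is geometrically irreducible.
\end{lemma}

\begin{proof}
Over $\bar F$, let $\cl Z$ be an irreducible proper closed subset of $G$ which is stable under conjugation. Then $\mu^{-1}(\cl Z)$ is irreducible, and we claim that it is not of the form $D\times C$. Otherwise $\cl Z\tilde x(t)^{-1}$ is independent of $t$. The stabilizer of $\cl Z$ under right translation is then an infinite closed normal subgroup of $G$. It must be $G$, which is absurd. The first assertion follows by applying this to the components of $G-G^\circ$.

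Let $L_1$ be the separable closure of $L$ in $F(Y)$. Then $L_1(C)=F(Y)^{W_1}$ for some subgroup $W_1$ of $W$. Let $V_1$ be the normalization of $V$ in $L_1$, and $X_1$ the normalization of $G$ in $F(X)^{W_1}$. Since $\mu$ is smooth, the pullback of $X_1$ is $V_1\times C$. The locus over which $X_1\to G$ is not \'etale is closed and stable under conjugation, and its inverse image under $\mu$ is a product with $C$. By the claim it is empty. The fibre of $X$ over $1$ is the flag variety, which is connected, so $X_1$ has just one geometric point over $1$. Therefore $X_1=G$ and $L_1=L$.
\end{proof}

Let $Q$ be the root lattice. For an abelian group $U$ with an action of $W$, write $U^\sharp=\Hom_W(Q,U)$. The coinvariants of $W$ on $Q$ form a finite group. Hence $U^\sharp$ is finite if $U$ is a multiplicative subgroup of a field and $W$ acts trivially on it. Define
$$\Lambda=(L[Y_L]^\times)^\sharp,\qquad \Lambda_0=(F[Y]^\times)^\sharp\subset\Lambda .$$
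The group $\Lambda$ is finitely generated, since a unit on $Y_L$ is determined up to a constant by its divisor at infinity.

\begin{lemma}\label{global}
The group $\Lambda_0$ has rank at most one.
\end{lemma}

\begin{proof}
Fix a split Borel subgroup $B$, with character group $X^*$. Each character defines a unit on $X$, and $W$ acts on these units as it does on $X^*$. The map
$$G\times B\times C\to X\times C,\qquad (h,b,t)\mapsto(hbh^{-1},hBh^{-1},t)$$
is dominant. Since $G$ has no nonconstant units, every unit on $G\times B\times C$ has the form $\chi(b)c(t)$. Thus $F[Y]^\times\subset X^*\times F[C]^\times$. The group $(F[C]^\times)^\sharp$ is finite. The group $(X^*)^\sharp$ has rank one, by Schur's lemma, since $W$ acts absolutely irreducibly on $Q\otimes\bb Q$.
\end{proof}

By Lemma \ref{geometry} there is a dense open set $V_0\subset V$ such that the following hold for $\gamma\in V_0(F)$. The element $\gamma\tilde x$ lies in $G^\circ(K)$. The torsor of Borel subgroups containing it is the spectrum of a field $K_\gamma$, in which $F$ is separably closed. Let $U_\gamma$ be the group of units of the integral closure of $F[C]$ in $K_\gamma$, and put $\Lambda_\gamma=U_\gamma^\sharp$. This group is also finitely generated. Shrink $V_0$ so that the values of elements of $\Lambda$ are units on the part of $Y$ above $V_0$. Restriction to the fibre then gives a homomorphism
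$$\Lambda\to\Lambda_\gamma,\qquad\lambda\mapsto\lambda|_\gamma .$$

\begin{lemma}\label{neron}
For all $\gamma$ in a large set, this homomorphism has finite cokernel.
\end{lemma}

\begin{proof}
There is a finite purely inseparable extension $L'/L$ such that $L'F(Y)$ is the function field of a smooth projective curve over $L'$ whose points at infinity are separable. In characteristic zero, $L'=L$. Let $V'$ be the normalization of $V_0$ in $L'$. After shrinking $V_0$, this curve extends to a smooth projective family $\cl Y\to V'$ with geometrically irreducible fibres, whose boundary $\cl B$ is finite \'etale over $V'$. We may also arrange that the fibre at the unique point $\gamma'$ above $\gamma\in V_0(F)$ has function field $F(\gamma')K_\gamma$. Let $\cl B_1,\dots,\cl B_r$ be the components of $\cl B$.

Let $J\to V'$ be the relative Jacobian. The group $J(V')$ is finitely generated, by the Mordell--Weil--N\'eron theorem \cite[Chapter 6]{La}. Fix a prime $\ell$ different from the characteristic. Choose a connected finite \'etale Galois cover of $V'$ which splits $\cl B$ and the covers $[\ell]^{-1}(\xi)$ for all $\xi\in J(V')$. This is possible because $J(V')/\ell J(V')$ is finite. Since $V'\to V_0$ is a universal homeomorphism, Lemma \ref{hilbert} gives a large set of $\gamma$ for which the fibre of this cover over $\gamma'$ is connected. Fix such a $\gamma$. Then each component of $\cl B$, and of each $[\ell]^{-1}(\xi)$, has a single point above $\gamma'$.

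Let $J_0$ be the group of sections of $J$ which vanish at $\gamma'$. If $\xi\in J_0$, then the origin of $J_{\gamma'}$ is a rational point of $[\ell]^{-1}(\xi)$. The component through it has degree one, so $\xi\in\ell J_0$. Thus $J_0=\ell J_0$, and $J_0$ is finite.

The divisor of an element of $U_\gamma$ on $\cl Y_{\gamma'}$ is the restriction of some $\sum n_i\cl B_i$. The class of $\sum n_i\cl B_i$ lies in $J_0$, so a nonzero multiple of it is principal on the generic fibre. A further multiple is the divisor of an element of $L[Y_L]^\times$, because $L'/L$ is purely inseparable.

Now let $\nu\in\Lambda_\gamma$. Since $Q$ is free, a nonzero multiple of $\operatorname{div}\circ\,\nu$ lifts to a homomorphism $Q\to L[Y_L]^\times$. The product of the $W$-conjugates of this lift is an element $\lambda\in\Lambda$ with $\operatorname{div}\circ\,\lambda=j\operatorname{div}\circ\,\nu$ for some $j\ge1$. Then $\lambda|_\gamma\,\nu^{-j}$ has constant values, and so it has finite order.
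\end{proof}

The rank of $\Lambda$ may exceed one. The extra elements are removed by arranging that they acquire denominators when specialized.

\begin{lemma}\label{integral}
For all $\gamma$ in a large set, the following holds. If $\lambda\in\Lambda$ and the values of $\lambda|_\gamma$ are integral over $R$, then $\lambda\in\Lambda_0$.
\end{lemma}

\begin{proof}
Since $Y$ is normal, $\lambda\in\Lambda_0$ if its values have order zero along each prime divisor $E$ of $Y$ which does not dominate $V$. Since $\Lambda$ is finitely generated, only finitely many $E$ need be considered. It is enough to treat one of them. It lies over $D\times C$ for some prime divisor $D$ of $V$. Choose $f\in F[V]$ of order one along $D$, and shrink $V_0$ so that $f$ has no zeros on it.

By Lemma \ref{geometry}, $Y$ is \'etale over $V\times C$ at the generic point of $E$, so $f$ is a uniformizer there. Thus each value of each $\lambda\in\Lambda$ has the form $f^je$, where $j$ is its order along $E$ and the units $e$ range over a finitely generated group. Spread out a neighbourhood of the generic point of $E$, inside the torsor of Borel subgroups, to an affine scheme $\cl U$ which is \'etale over $G\times_O\Spec R$. We may assume that $f$ is regular on $\cl U$ and that each $e$ is a unit on $\cl U$.

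Apply Lemma \ref{cheb}, with the trivial cover, to a normal affine open subset of the closure of $E$ in $\cl U$. For infinitely many $\fk p$ we obtain a point $z$ of this closure with residue field $O/\fk p$. Let $y\in G(O/\fk p)$ and $\fk m\in\Spec R$ be its images. Suppose that $\gamma\in V_0(F)$ reduces to $y$. Pull back $\cl U$ along the map $\Spec R_{\fk m}\to G\times_O\Spec R$ defined by $\gamma$, and let $\cl S$ be the local ring at $z$. It is essentially \'etale over $R_{\fk m}$, so it is a normal domain with fraction field $K_\gamma$.

In $\cl S$ the element $f(\gamma)$ is nonzero and lies in the maximal ideal, while each $e$ restricts to a unit. If the values of $\lambda|_\gamma$ are integral over $R$, then they are units of $\cl S$, since they form a group. Hence $j=0$ for every value of $\lambda$. The condition $\gamma\in V_0(F)$ is also large, by Lemma \ref{hilbert}.
\end{proof}

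\begin{proof}[Proof of Proposition \ref{few}]
Let $\gamma$ satisfy Lemmas \ref{neron} and \ref{integral}. The centralizer of $\pi(\gamma)x$ in $H$ is a torus $T$. The canonical Borel subgroup over $K_\gamma$ identifies its character group with $Q$. Each $u\in T(K)$ defines a $W$-equivariant homomorphism
$$\nu_u:Q\to K_\gamma^\times,\qquad \nu_u(\alpha)=\alpha(u),$$
and $u\mapsto\nu_u$ is injective. Suppose that $u\in\GL_n(R)$. For each root $\alpha$, the value $\alpha(u)$ is an eigenvalue of $\Ad u$, so it is integral over $R$. Hence $\nu_u\in\Lambda_\gamma$. By Lemma \ref{neron}, a positive power of $\nu_u$ is equal to $\lambda|_\gamma$ for some $\lambda\in\Lambda$. By Lemma \ref{integral}, $\lambda\in\Lambda_0$. The result now follows from Lemma \ref{global}.
\end{proof}

\section{Endomorphisms of lattices}\label{endo}

Fix a finite generating tuple $s$ of $\Gamma$. Elements of $\Gamma$ will be written as words in $s$ when they occur in formulas.

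\begin{proposition}\label{prime}
In each case of Theorem \ref{main}, the orbit of $s$ under the automorphism group of $\Gamma$ is defined by a first order formula without parameters.
\end{proposition}

In characteristic zero this is proved in \cite[Section 4]{ALM}. The difficulty in characteristic $p$ is that $\Gamma$ may be isomorphic to many of its subgroups of infinite index.

By Hilbert's basis theorem, a system of equations in a linear group is equivalent to a finite subsystem. Thus finitely many relations ensure that a tuple in $\Gamma$ is the image of $s$ under an endomorphism $\varphi$. Let $\psi$ be the conjunction of these relations with the inequation $g_1^j\ne1$, where $g_1\in\Gamma$ has infinite order and $j$ is a common multiple of the orders of the torsion elements. If $\varphi(s)$ satisfies $\psi$, then $\varphi$ has infinite image.

We use two theorems about $S$-arithmetic subgroups of $H(k)$ \cite[Chapter VIII, Theorems A and C]{Mar}, \cite{Ve}.
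\begin{itemize}
\item[$\bullet$] Every nontrivial normal subgroup has finite index.
\item[$\bullet$] A homomorphism with Zariski dense image into $H'(l)$, where $H'$ is absolutely simple and adjoint over a field $l$, has the form $\eta\circ\sigma$. Here $\sigma:k\to l$ is a field embedding, $\eta:{}^\sigma\! H\to H'$ is a special $l$-isogeny, and both are unique.
\end{itemize}
By the first, $\varphi$ is injective. The identity component of the Zariski closure of $\varphi(\Gamma)$ therefore has a simple quotient. By the second, this quotient has the same dimension as $H$. Hence $\varphi(\Gamma)$ is Zariski dense and $\varphi=\eta\circ\sigma$ with $\sigma:k\to k$. In particular $\varphi$ extends to an automorphism of the abstract group $H(\bar k)$, which we also call $\varphi$.

The isogeny $\eta$ is either an isomorphism or an exceptional isogeny of type $B_2$, $F_4$ or $G_2$. Define $m(\varphi)$ to be $[k:\sigma k]$ in the first case and $\sqrt p\,[k:\sigma k]$ in the second. The function $m$ is multiplicative, because the composite of two exceptional isogenies is the Frobenius map followed by an isomorphism.

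If $m(\varphi)=1$ then $\varphi$ is an automorphism of $\Gamma$. Indeed, $k$ has finitely many automorphisms, so a power of $\varphi$ is conjugation by some $c\in H(k)$. The lattices $c\Gamma c^{-1}\subset\Gamma$ have the same covolume in $H(k_S)$, and so they are equal. In characteristic zero we always have $m(\varphi)=1$, which settles case (c).

From now on $k$ has characteristic $p$. The group $\Gamma$ is unbounded precisely at the places of $S$. Hence every place lying over $S$, with respect to $\sigma$, belongs to $S$. Since $S$ is finite,
\begin{equation}\label{places}
\text{the set of places lying over $S$ is equal to $S$.}
\end{equation}
In particular $\sigma(O)\subset O$.

\begin{proof}[Proof in case {\rm(a)}]
Some simple $k$-root of $H$ has coefficient at most $2$ in the highest $k$-root. Let $P=MN$ be a Levi decomposition of the corresponding maximal parabolic $k$-subgroup. The unipotent radical $N$ has nilpotency class at most $2$. Its centralizer in $H(\bar k)$ is its centre $N_0$. The group $N_0$ is a product of root groups \cite[Proposition 14.4]{Bo}, and both $N_0$ and $N$ are split unipotent $k$-groups. Their intersections with $\Gamma$ are therefore Zariski dense in them. Moreover
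\begin{equation}\label{radical}
N=\{u\in H(\bar k):[u,N]\subset N_0,\ [u,N_0]=1\}.
\end{equation}
Indeed, the right hand side is a normal subgroup of $P$ containing $N$. Its quotient by $N_0$ embeds in $\Hom(N,N_0)$, so its elements are unipotent, and it must equal $N$.

It follows that $N_0$ and $N$ are the solution sets in $H(\bar k)$ of finite systems of equations with coefficients in $\Gamma$. When $s$ is replaced by $\varphi(s)$, the same systems define $\varphi(N_0)$ and $\varphi(N)$. These are the corresponding subgroups of the parabolic $k$-subgroup $\varphi(P)$.

The group $M\cap\Gamma$ is a lattice in the subgroup of $M(k_S)$ on which the $k$-characters of $M$ have absolute value one. These characters form a group of rank one and $d\ge2$, so $M\cap\Gamma$ is infinite. If it were a torsion group, then the identity component of its Zariski closure would be a nontrivial unipotent group normalized by $M(k)$, which is impossible. Thus $M\cap\Gamma$ contains an element $g$ of infinite order. After taking a power, $g$ lies in a maximal $k$-torus $T$ of $M$ and $g\equiv1$ modulo a fixed prime $\fk p$ of $O$.

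Some root $\alpha$ of $N$ satisfies $\alpha(g)\ne1$. Let $\cl V$ be $N_0$ if $\alpha$ is a root of $N_0$, and $N/N_0$ otherwise. This commutative group is a direct product of root groups over a separable closure of $k$. It is therefore a $k$-vector space on which $T$ acts linearly. The same is true of $\varphi(\cl V)$ and $\varphi(T)$. Let $A_\varphi$ be the subgroup of $\varphi(\cl V)$ coming from $\Gamma$, namely
$$\varphi(N_0)\cap\Gamma\quad\text{or}\quad(\varphi(N)\cap\Gamma)/(\varphi(N_0)\cap\Gamma).$$
It is commensurable with an $O$-lattice. Since $\varphi(g)$ is semisimple,
$$i(\varphi):=\bigl[(\varphi(g)-1)A_\varphi:(\varphi(g)-1)^2A_\varphi\bigr]=\prod_{v\in S}|\delta_\varphi|_v ,$$
where $\delta_\varphi\in O$ is the product of the nonzero eigenvalues of $\varphi(g)-1$ on $\varphi(\cl V)$. There is at least one such eigenvalue, and each has the form $\sigma(\beta(g)-1)$ or $\sigma(\beta(g)-1)^p$ for a root $\beta$. Hence $\delta_\varphi\in\sigma(\fk p)O$. By \eqref{places} and the product formula,
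$$i(\varphi)\ge|O/\fk p|^{[k:\sigma k]}.$$
The inequality $i(\varphi)\le i(\mathrm{id})$ is a first order condition on $\varphi(s)$. Its conjunction with $\psi$ is a formula $\theta$ which holds for $s$ and which bounds $m(\varphi)$.

Choose $\varphi_0$ with $m(\varphi_0)$ maximal among those for which $\varphi_0(s)$ satisfies $\theta$. Write $\varphi_0(s)=w(s)$, where $w$ is a tuple of words. The formula $\theta(\,\cdot\,)\wedge\theta(w(\,\cdot\,))$ holds for $s$. If it holds for $\varphi(s)$, then $\varphi\varphi_0(s)$ satisfies $\theta$. Thus $m(\varphi)m(\varphi_0)\le m(\varphi_0)$, and $m(\varphi)=1$.
\end{proof}

\begin{proof}[Proof in case {\rm(b)}]
An anisotropic group over a global function field has type $A$ \cite{Ha}, so $\eta$ is an isomorphism. Put $\chi=2g_k-2+\sum_{v\in S}\deg v$, where $g_k$ is the genus of $k$. By hypothesis $\chi>0$. If $k/\sigma k$ is separable, then \eqref{places} and the Riemann--Hurwitz formula give $\chi\ge[k:\sigma k]\chi$, so $m(\varphi)=1$. It remains to exclude the endomorphisms with $\sigma k\subset k^p$.

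Let $\cl R$ be the $O$-span of $\Ad\Gamma$, which is an order in the $k$-span of $\Ad H(k)$. Define
\begin{align*}
\Gamma^+&=\{\gamma\in H(k):\Ad\gamma^{\pm1}\in\cl R\},\\
\Gamma^\flat&=\{\gamma\in H(k^{1/p}):\Ad\gamma^{\pm1}\in O^{1/p}\cl R\}.
\end{align*}
These groups contain $\Gamma$ and are $S$-arithmetic over $k$ and $k^{1/p}$ respectively. Let $\Gamma''$ be the intersection of the subgroups of $\Gamma^\flat$ of index at most $[\Gamma^+:\Gamma]$. Then $\Gamma'=\Gamma\Gamma''$ has finite index in $\Gamma^\flat$.

Suppose that $\sigma k\subset k^p$. Then $\sigma(O^{1/p})\subset O$. Since $\eta$ is an isomorphism, $\varphi$ acts $\sigma$-semilinearly on the span of $\Ad H(\bar k)$. It follows that $\varphi(\Gamma^\flat)\subset\Gamma^+$, and hence that $\varphi(\Gamma')\subset\Gamma$. Thus $\varphi$ extends to a homomorphism $\Gamma'\to\Gamma$. The identity map of $\Gamma$ has no such extension, since superrigidity would give a field embedding $k^{1/p}\to k$ which is the identity on $k$.

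The group $\Gamma'$ is finitely generated and $\Gamma$ is linear. The existence of an extension is therefore expressed by an existential formula in $\varphi(s)$. The conjunction of $\psi$ with the negation of this formula defines the orbit of $s$.
\end{proof}

\section{First order rigidity}\label{rigidity}

We now allow $\Gamma$ to have a finite centre.

\begin{proof}[Proof of Theorem \ref{extension}]
The centre is a finite definable set, so $Z(\Delta)=Z(\Gamma)$, and $\Gamma/Z(\Gamma)$ is an elementary subgroup of $\Delta/Z(\Gamma)$. We may therefore assume that $\Gamma\subset H(k)$.

Every finite system of equations and inequations over $\Gamma$ which is solvable in $\Delta$ is solvable in $\Gamma$. Hence $\Delta$ embeds in an ultrapower $\Gamma^*\subset H(k^*)$, by a map which is the identity on $\Gamma$. Let $R\subset k^*$ be the $O$-algebra generated by the entries of the elements of $\Delta$. It is a finitely generated domain, and $\Delta\subset\GL_n(R)$.

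Suppose that there exists $x\in\Delta-\Gamma$. The field $k$ is algebraically closed in $k^*$, and $\Gamma^*\cap H(k)=\Gamma$. Thus $x$ has an entry which is transcendental over $k$. The same is true of $xh$ for each $h$ in the set $\Xi$ of Proposition \ref{many}. Apply Proposition \ref{few} to these finitely many elements. By properties (1) and (3) of large sets, there exists $\gamma\in\Gamma$ such that $Z_\Delta(\gamma xh)$ is a finitely generated abelian group of rank at most one for every $h\in\Xi$.

Choose a prime $\ell$ such that $\Gamma$, and hence $\Delta$, has no element of order $\ell$. By Proposition \ref{many}, $\Gamma$ satisfies the following first order sentence with parameters in $\Xi$.
\begin{itemize}
\item[$\bullet$] For every $g$ there exists $h\in\Xi$ such that the centralizer of $gh$ is abelian and its subgroup of $\ell$-th powers has index at least $\ell^2$.
\end{itemize}
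In $\Delta$, with $g=\gamma x$, each of these indices is at most $\ell$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $s$ generate $\Gamma$. Consider the formula which says that a tuple satisfies the relations of $s$, that the words representing nontrivial elements of $Z(\Gamma)$ take nontrivial central values on it, and that its image modulo the centre satisfies the formula of Proposition \ref{prime}. Finitely many relations suffice, since $\Gamma$ is linear. Such a tuple defines an endomorphism which is bijective on $Z(\Gamma)$ and on $\Gamma/Z(\Gamma)$. Thus this formula $\theta$ defines the orbit of $s$ under the automorphism group of $\Gamma$.

Let $\Delta$ be a finitely generated group with the same theory as $\Gamma$. We argue as in \cite{OS}. Some tuple $s'$ in $\Delta$ satisfies $\theta$. Any formula satisfied by $s$ is implied by $\theta$ in $\Gamma$, and hence also in $\Delta$. Therefore $s\mapsto s'$ identifies $\Gamma$ with an elementary subgroup of $\Delta$. By Theorem \ref{extension}, this subgroup is $\Delta$.
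\end{proof}

For the lattices considered in \cite{RS}, Theorem \ref{main} and Sela's theorem together give a complete answer.

\begin{corollary}
Let $\Gamma$ be a torsion-free irreducible uniform lattice in a connected linear semisimple Lie group without compact factors. Then $\Gamma$ is first order rigid if and only if the real rank is at least two.
\end{corollary}

\begin{remark}\label{left}
The only higher rank lattices not covered by Theorem \ref{main} are the uniform ones with $k=\bb F_q(t)$ and $\sum_{v\in S}\deg v\le2$. Theorem \ref{extension} applies to them, but we have not proved Proposition \ref{prime} for them, and their first order rigidity is left open. The Riemann--Hurwitz formula does not exclude separable embeddings $\sigma$ of large degree in this case, and there is no proper parabolic $k$-subgroup with which to bound that degree.
\end{remark}

\end{document}
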